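\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BJ}{\mathsf{J}}
\newcommand{\BI}{\mathsf{I}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\wt}{\mathrm{wt}}
\newtheorem{assumption}{Assumption}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\title{Product Laws and Gumbel Fluctuations for Longest Increasing Subsequences with a Smooth Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\begin{abstract}
We study the length $L_n$ of the longest increasing subsequence among $n$ independent points with a smooth positive density on the unit square. Deuschel and Zeitouni showed that $L_n/\sqrt n$ converges to the value of a variational problem. We find the limit law of $L_n$ for every such density. If all maximizing curves are nondegenerate, the fluctuations have order $n^{1/6}$ and the limiting distribution function is a product with one factor for each curve. Each factor is given by the directed landscape in a quadratic potential. If some maximizing curve is degenerate, then $L_n$ is shifted upwards by an amount of order $n^{1/6}(\log n)^{2/3}$ and has Gumbel fluctuations of order $n^{1/6}(\log n)^{-1/3}$. Both results come from a decoupling of last passage times.
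\end{abstract}

\section{Introduction}

Draw $n$ independent points from a strictly positive probability density $\rho\in C^\infty([0,1]^2)$. By a \emph{curve} we mean a continuous path $(a(t),b(t))$ with both coordinates nondecreasing. Let $L_n$ be the largest number of sample points on one curve. This is the length of the longest increasing subsequence of the permutation defined by the sample. Deuschel and Zeitouni \cite{DZ95} proved that, in probability,
\begin{equation}\label{DZ}
\frac{L_n}{\sqrt n}\to 2J,\qquad J=\max\int\sqrt{\rho(a,b)\,\dot a\,\dot b}\;dt,
\end{equation}
where the maximum is over curves from $\mathbf 0=(0,0)$ to $\mathbf 1=(1,1)$. For $\rho\equiv1$, Baik, Deift and Johansson \cite{BDJ99} showed that $n^{-1/6}(L_n-2\sqrt n)$ converges to the GUE Tracy--Widom law. This extends to product densities by a change of variables. For other densities the exact formulas are lost.

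Our subject is the limit law of $L_n$ for general $\rho$. The possible behaviors can be seen in the family
\begin{equation}\label{example}
\rho_A(a,b)=\frac{1+A(a-b)^2}{1+A/6},\qquad A\geq0.
\end{equation}
For $A\le\pi^2/4$ the diagonal is the only maximizer in \eqref{DZ}. For $A>\pi^2/4$ it is no longer optimal, and maximizers come in mirror pairs. They compete like the two characteristics that meet at a shock. Our main results, Theorems \ref{thmprod} and \ref{thmgumbel}, give the following for this family.

\begin{cor}\label{corintro}
Let $\rho=\rho_A$ and $\ell=\sqrt{n/(1+A/6)}$.
\begin{itemize}
\item[i)] If $0\le A<\pi^2/4$, then $\ell^{-1/3}(L_n-2\ell)$ converges in law to the variable $\chi_{-4A}$ defined in \eqref{chi}.
\item[ii)] If $A=\pi^2/4$, there are $m_n=(\frac18\log\ell)^{2/3}+O(1)$ such that for all $u\in\R$
\[
\lim_{n\to\infty}\Pb\left(\frac{L_n-2\ell}{\ell^{1/3}}\le m_n+\frac{u}{2\sqrt{m_n}}\right)=e^{-e^{-u}}.
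\]
\end{itemize}
\end{cor}

\subsection{Increasing Subsequences and Last Passage Percolation}\label{model}

Put $\ell=J\sqrt n$ and $\varrho=\rho/J^2$. The \emph{length} of a curve is $\int(\varrho\,\dot a\,\dot b)^{1/2}$, and $d(p,p')$ is the maximal length of a curve from $p$ to $p'$. Thus $d(\mathbf 0,\mathbf 1)=1$. The \emph{level} of $(a,b)$ is $\tau=(a+b)/2$. A curve can be written as $(\tau+\psi(\tau),\tau-\psi(\tau))$ with $\psi$ a $1$-Lipschitz function. Distances between curves refer to the supremum norm of $\psi$.

Let $\Pi$ be a Poisson process of intensity $n\rho=\ell^2\varrho$, and let $L(\Pi)$ be the largest number of its points on one curve. For $n'\le n''$, exchangeability gives $\E(L_{n''}-L_{n'})\le(1-n'/n'')\E L_{n''}$. Also $\E L_{n''}\le C\sqrt{n''}$, by a first moment bound. If $\Pi$ is built from a Poisson number of the sample points, it follows that $\E|L_n-L(\Pi)|\le C$. We may therefore work with $L(\Pi)$.

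Locally we use scaled coordinates, in which $(x,t)$ stands for the point
\[
(\ell t+\ell^{2/3}x,\;\ell t-\ell^{2/3}x)\in\R^2 .
\]
A curve then becomes a \emph{path}, that is, an $\ell^{1/3}$-Lipschitz function $\gamma:[t,t']\to\R$. Its weight in a point process is
\[
\wt(\gamma)=\ell^{-1/3}\big(\#\{\text{points on $\gamma$ with time in }(t,t']\}-2\ell(t'-t)\big).
\]
Weights add when paths are concatenated. For $|v|\le\ell^{2/3}/2$, let $\Pi^v$ be a Poisson process on $\R^2$ of intensity $\mu_v^2=1-v\ell^{-2/3}$. We obtain all Poisson processes on $\R^2$ from one marked process, so that they increase with the intensity. Let $\LL^v_\ell(x,t;x',t')$ be the maximal $\Pi^v$-weight of a path from $(x,t)$ to $(x',t')$, or $-\infty$ if there is no such path. Write $\LL_\ell=\LL^0_\ell$. Dilation by $\mu=\mu_v$ shows that, as processes,
\begin{equation}\label{dilate}
\LL^v_\ell(x,t;x',t')\overset{d}{=}\mu^{1/3}\LL_{\mu\ell}(\mu^{1/3}x,t;\mu^{1/3}x',t')+2(\mu-1)\ell^{2/3}(t'-t).
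\end{equation}

\subsection{Related Works}\label{related}

Large deviations for $L_n$ were studied in \cite{DZ99}, and Talagrand's inequality \cite{Ta95} gives concentration on the scale $n^{1/4}$. Bachmat \cite{Ba06} read \eqref{DZ} as a problem in Lorentzian geometry, as we do. See \cite{MS13,BD26} for increasing subsequences in related models, and \cite{BS26} for an analogue of \eqref{DZ} for convex chains. We now state the known results that our proofs use.

\paragraph{i) Tails.} Let $G_N$ be the largest number of points of a rate one Poisson process on a curve in a rectangle of area $N^2$. Sepp\"al\"ainen \cite{Se98} proved that for $x\geq2$
\[
-N^{-1}\log\Pb(G_N\geq xN)\to2x\cosh^{-1}(x/2)-2\sqrt{x^2-4}.
\]
By superadditivity and a Legendre transform this gives
\begin{equation}\label{mgf}
\E e^{\lambda G_N}\le e^{4N\sinh(\lambda/2)},\qquad\lambda,N\geq0.
\end{equation}
By \cite[Lemma 7.1]{BDJ99}, see also \cite{LMR02}, for $N\geq1$ and $z\geq0$,
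\begin{equation}\label{lowtail}
\Pb(G_N\le2N-zN^{1/3})\le Ce^{-cz^{3/2}}.
\end{equation}

\paragraph{ii) The multilayer droplet \cite[Sections 2, 3]{PS02}.} For $|y|\le N$, let $\hh_0(y)$ be the largest number of points of a rate one process on a curve in $[0,N+y]\times[0,N-y]$. This is the top line of a family $\hh_0>\hh_{-1}>\cdots$ of integer valued functions. They satisfy $\hh_j(\pm N)=j$ and have finitely many jumps in total, each of size $\pm1$. The law of the family is proportional to Lebesgue measure on the jump positions.

Fix $y\geq0$, and put $N'=\sqrt{N^2-y^2}$ and $\zeta=(N-y)/(N+y)$. Let $\BJ_x$ be the Bessel function of order $x$ at $2N'$. Each of the sets $\{\hh_j(\pm y)\}_j$ is determinantal with kernel $\sum_{i\geq0}\BJ_{x+i}\BJ_{x'+i}$. For $y>0$, the probability that $x$ is occupied at $-y$ and $x'$ is occupied at $y$ equals
\begin{equation}\label{twopoint}
P_2(x,x')=\sum_{i\geq0}\BJ_{x+i}^2\sum_{i\geq0}\BJ_{x'+i}^2+\sum_{i\geq0}\zeta^i\BJ_{x+i}\BJ_{x'+i}\sum_{i<0}\zeta^{-i}\BJ_{x+i}\BJ_{x'+i}.
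\end{equation}
For $x\geq2N'$ the sequence $\BJ_x$ is positive, and it is log-concave by the Tur\'an inequality \cite{Sz50}. By \cite[(10.20.4)]{DLMF}, as $N'\to\infty$,
\begin{equation}\label{olver}
\BJ_{2N'+zN'^{1/3}}=(1+o(1))N'^{-1/3}\mathrm{Ai}(z)\quad\text{uniformly for }0\le z\le(\log N')^2.
\end{equation}
For a symmetric determinantal kernel, a set with expected number of points $\Lambda$ is empty with probability at most $e^{-\Lambda}$. So for large $N$ and $1\le z\le\log N$,
\begin{equation}\label{uplow}
\Pb(G_N>2N+zN^{1/3})\geq cz^{-3/2}e^{-\frac43z^{3/2}}.
\end{equation}

\paragraph{iii) The directed landscape.} By \cite[Theorem 1.7, Remark 1.10]{DV21}, $\LL_\ell$ converges in law to the directed landscape $\LL$ of \cite{DOV22}, uniformly on compact subsets of $\{t<t'\}$. The function $\LL$ is continuous. For $t$ between the times of $p$ and $p'$ it satisfies $\LL(p;p')=\max_x[\LL(p;x,t)+\LL(x,t;p')]$. The variable $\LL(0,0;0,1)$ has the GUE Tracy--Widom law.

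\paragraph{iv) Geodesics.} Extend $\varrho$ to a smooth positive function on $\R^2$. The metric $\varrho\,da\,db$ is globally hyperbolic, so the following holds \cite[Chapters 4, 6, 9, 10]{BEE96}. The function $d$ is continuous. If both coordinates of $p'$ exceed those of $p$, a maximizer from $p$ to $p'$ exists, and every maximizer is a smooth geodesic with $\dot a,\dot b>0$. Call $(p,p')$ \emph{regular} if the maximizer is unique and has no conjugate points. The latter means that its second variation is negative definite. Every proper initial or final segment of a maximizer joins a regular pair. Regularity persists when one endpoint is moved slightly, and the maximizer and its length depend smoothly on that endpoint.

\paragraph{v) Poisson approximation \cite[Theorem 1]{AGG89}.} Let $E_i$ be finitely many events, each independent of the family $(E_j:|i-j|>M)$. Then
\begin{equation}\label{stein}
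\Big|\Pb\big(\textstyle\bigcap_iE_i^c\big)-e^{-\sum_i\Pb(E_i)}\Big|\le\displaystyle\sum_{|i-j|\le M}\Pb(E_i)\Pb(E_j)+\sum_{0<|i-j|\le M}\Pb(E_i\cap E_j).
\end{equation}

\medskip
Our starting point is Nejjar's decoupling argument \cite{Ne18}. He showed that two last passage times to a common endpoint become independent when their starting points are far apart on the scale of transversal fluctuations. The argument has three steps.
\begin{itemize}
\item The FKG inequality bounds the joint distribution function from below by the product.
\item A fraction $\varepsilon$ of a path is cut off at the common endpoint. This costs only $\varepsilon^{1/3}$ on the fluctuation scale.
\item The remaining paths are confined to disjoint deterministic sets.
\end{itemize}
It refines the proof of the product law at shocks in \cite{FN15}, which used slow decorrelation \cite{CFP12}.

\subsection{Contributions of this paper}

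We determine the order of the fluctuations of $L_n$, and their limit law, for every smooth positive density. To our knowledge the literature contains neither for general $\rho$. We assume nothing about uniqueness or nondegeneracy of maximizers. Exactly two cases occur: a finite product law (Theorem \ref{thmprod}) and the Gumbel law (Theorem \ref{thmgumbel}).

Two quantities remain implicit. The factors of the product are defined by a variational problem, and we have no closed formula for them. In the Gumbel case the centering is a quantile. We compute its leading term, but not its expansion down to the scale of the fluctuations.

\subsubsection{Methods of proof}

All competing curves meet at $\mathbf 0$ and $\mathbf 1$, and we decouple them by the cutting and confinement of \cite{Ne18}. In the nondegenerate case there are finitely many competitors. In the degenerate case their number is a power of $n$, and we take $\varepsilon$ to be a negative power of $\log n$. Three further ingredients are needed.

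The first is a localization bound near a geodesic, with the sharp constant in the upper tail (Proposition \ref{proploc}). To make bounds uniform in the endpoints, we step back to fixed endpoints, as in \cite{BSS16} and the maximal inequality of \cite{DV21}.

The second is that changing the intensity by order $\ell^{-2/3}$ only adds a drift to the limiting landscape (Lemma \ref{lemthin}). Thinning one optimal path loses twice the correct amount, so it does not prove this. We close the gap by exchanging time slabs one at a time. A Lindeberg exchange of this kind is used in \cite{DZh24} to characterize the directed landscape.

The third is that the upper tail of a single competitor is locally exponential (Proposition \ref{propreg}). A short initial slab is nearly homogeneous, and there we shift the top line of the multilayer droplet. The picture of a high top line detaching from the other lines comes from \cite{GH22}, and tail ratios of this type appear for homogeneous models in \cite{GHZ23}. The growth $(\log n)^{2/3}$ is that of the maximum of the $\mathrm{Airy}_2$ process over a long interval \cite{BB24}.

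\medskip
\textit{Outline.} Section \ref{results} states the theorems. Section \ref{secloc} contains the localization bounds. Section \ref{secprod} treats nondegenerate maximizers and Section \ref{secgum} degenerate ones.

\medskip
\textbf{Notation.} We write $\|\cdot\|$ for the supremum norm. Constants $C,c>0$ may depend on $\rho$ and may change from line to line. All estimates are for sufficiently large $\ell$.

\section{Main Results}\label{results}

\subsection{The Order of a Density}

For $|w|\le\frac12$ let $p_w=(\frac12+w,\frac12-w)$, and put
\[
g(w)=d(\mathbf 0,p_w)+d(p_w,\mathbf 1)\le1,\qquad\mathcal M=\{w:g(w)=1\}.
\]
By iv), $\mathcal M$ is a compact subset of $(-\frac12,\frac12)$. For $w$ near $\mathcal M$, the pairs $(\mathbf 0,p_w)$ and $(p_w,\mathbf 1)$ are regular and $g$ is smooth. For such $w$, let $\Gamma_w$ be the concatenation of the two maximizers, which we call its \emph{halves}. The maximizers in \eqref{DZ} are exactly the $\Gamma_w$ with $w\in\mathcal M$.

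Let $2k$ be the largest order to which $1-g$ vanishes at a point of $\mathcal M$. We call $k\in\{1,2,\ldots,\infty\}$ the \emph{order} of $\rho$. If no zero has infinite order, the zeros are isolated and $\mathcal M$ is finite. The case $k=1$ means that $\mathbf 0$ and $\mathbf 1$ are not conjugate along any maximizer, see Lemma \ref{lemconj}.

\subsection{Product Laws}

For $w\in\mathcal M$, parametrize $\Gamma_w$ by length $t\in[0,1]$ and set
\begin{equation}\label{K}
K_w(t)=\frac{2\,\partial_a\partial_b\log\varrho}{\varrho}\,(\Gamma_w(t)).
\end{equation}
As in \cite{DOV22}, a continuous $\gamma:[0,1]\to\R$ has length
\[
|\gamma|_{\LL}=\inf\sum_i\LL(\gamma(t_{i-1}),t_{i-1};\gamma(t_i),t_i)
\]
in the landscape, the infimum being over finite partitions of $[0,1]$. For continuous $K$ define
\begin{equation}\label{chi}
\chi_K=\sup_{\gamma(0)=\gamma(1)=0}\left\{|\gamma|_{\LL}-\int_0^1K(t)\gamma(t)^2\,dt\right\},\qquad F_K(z)=\Pb(\chi_K\le z).
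\end{equation}
In particular $F_0=F_{\mathrm{GUE}}$.

\begin{thm}\label{thmprod}
Suppose $k=1$. Then each $\chi_{K_w}$, $w\in\mathcal M$, is almost surely finite, and
\[
\lim_{n\to\infty}\Pb\left(\frac{L_n-2\ell}{\ell^{1/3}}\le z\right)=\prod_{w\in\mathcal M}F_{K_w}(z)
\]
at every continuity point of the right hand side.
\end{thm}

\subsection{Gumbel Fluctuations}

\begin{thm}\label{thmgumbel}
Suppose $2\le k\le\infty$, and let
\[
s_n=\left(\frac14\Big(1-\frac1k\Big)\log\ell\right)^{2/3}.
\]
There are numbers $m_n=(1+o(1))s_n$ such that for all $u\in\R$
\[
\lim_{n\to\infty}\Pb\left(\frac{L_n-2\ell}{\ell^{1/3}}\le m_n+\frac{u}{2\sqrt{s_n}}\right)=e^{-e^{-u}}.
\]
If $k<\infty$, then $m_n=s_n+O(1)$.
\end{thm}

Together, the two theorems show that for every smooth positive density
\[
\frac{L_n-2J\sqrt n}{n^{1/6}(\log n)^{2/3}}\to\frac{J^{1/3}}{4}\Big(1-\frac1k\Big)^{2/3}\quad\text{in probability}.
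\]

\section{Localization of maximizing paths}\label{secloc}

We phrase upper tail bounds through exponential moments. If $\E e^{\theta Y}\le e^{\theta^3/12+C\theta}$ for $\theta=2\sqrt z$, then $\Pb(Y>z)\le e^{-\frac43z^{3/2}+2C\sqrt z}$.

\subsection{Constant intensity}

\begin{lem}\label{lemenv}
For every interval $I\subset[0,1]$ there is a variable $\xi_I\geq0$, determined by the marked points with time in $I$, such that
\begin{equation}\label{ximgf}
\E e^{\theta\xi_I}\le e^{|I|\theta^3/12+C\theta},\qquad1\le\theta\le3\log\ell.
\end{equation}
Moreover, for all $t\le t'$ in $I$, all $x,x',v$, and all $h\in(0,1]$ with $h\geq t'-t$,
\begin{equation}\label{env}
\LL^v_\ell(x,t;x',t')\le\xi_I+\sqrt{|v|}+\sqrt{\frac{|x|+|x'|}{h}}-v(t'-t)-\mu_v\frac{(x'-x)^2}{h}.
\end{equation}
\end{lem}

\begin{proof}
For $r\geq1$ and $T\le5$, let $S$ be the supremum of $\LL_\ell(p;p')$ over $p,p'\in[-r,r]^2$ whose times differ by at most $T$. We first show that
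\begin{equation}\label{base}
\E e^{\theta S}\le r^4e^{T\theta^3/12+C\theta}.
\end{equation}
Round $p$ down and $p'$ up to the unscaled lattice $\Z^2$. This loses $O(\ell^{-1/3})$, so we may consider lattice points only. Divide the scaled plane into cells of width $\theta^{-1}$ and duration $\theta^{-2}$, and fix two cells $B,B'$. Let $q$ lie a time $\theta^{-2}$ before the middle of the bottom of $B$. Let $q'$ lie a time $\theta^{-2}$ after the middle of the top of $B'$. By \eqref{lowtail}, each $\LL_\ell(q;p)$ with $p\in B$, and each $\LL_\ell(p';q')$ with $p'\in B'$, is at least $-C_0$ with probability at least $\frac12$.

Order the lattice points of $B'$ by time. Consider the first $p'$ with $\max_{p\in B}\LL_\ell(p;p')\geq z$. The event that a given $p'$ is the first one is independent of $\LL_\ell(p';q')$. Using this, and then the same argument backwards in time for $B$, we get
\[
\Pb\Big(\max_{B\times B'}\LL_\ell\geq z\Big)\le2\Pb\Big(\max_{p\in B}\LL_\ell(p;q')\geq z-C_0\Big)\le4\Pb\big(\LL_\ell(q;q')\geq z-2C_0\big).
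\]
There are at most $Cr^4\theta^6$ relevant pairs of cells. For these, the times of $q$ and $q'$ differ by at most $T+5\theta^{-2}$. Apply \eqref{mgf} with $\lambda=\theta\ell^{-1/3}$ and $4\sinh(\lambda/2)=2\lambda+\lambda^3/12+O(\lambda^5)$. This gives \eqref{base}.

Now take integers $v$, $r\geq1$ and $|j|\le\ell^{1/3}$. Define $\phi$ by $\sinh\phi=j\ell^{-1/3}$. The order preserving map $(a,b)\mapsto\mu_v(e^{-\phi}a,e^{\phi}b)$ sends $\Pi^v$ to a rate one process. A pair of points with increments $\Delta x,\Delta t$ is sent to a pair with time increment
\[
\Delta t'=\mu_v(\cosh\phi\,\Delta t-j\ell^{-2/3}\Delta x).
\]
Let $\LL'$ be the maximal weight between the images. Then
\begin{equation}\label{boost}
\LL^v_\ell=\LL'+2\ell^{2/3}(\Delta t'-\Delta t)\le\LL'-v\Delta t+\mu_v(j^2\Delta t-2j\Delta x).
\end{equation}
Let $S_{v,j,r}$ be the supremum of $\LL'$ over images of pairs in $[-r,r]\times I$. The images have scaled coordinates at most $C(r+|j|)$. For pairs joined by a path we have $\Delta t'\le\mu_ve^{|\phi|}|I|$, which is at most $5$ and at most $|I|+C(|v|\ell^{-2/3}+|j|\ell^{-1/3})$. Put
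\[
\xi_I=C+\sup_{v,j,r}\Big(S_{v,j,r}-\tfrac12\big(\sqrt{|v|}+\sqrt{|j|}+\sqrt r\big)\Big).
\]
In our range, $C\theta^2(|v|\ell^{-2/3}+|j|\ell^{-1/3})\le\frac14(\sqrt{|v|}+\sqrt{|j|})$. Summing \eqref{base} over $v,j,r$ therefore gives \eqref{ximgf}.

For \eqref{env}, let $j$ be $\Delta x/h$ rounded towards zero. Then $j^2\Delta t-2j\Delta x\le1-(\Delta x)^2/h$, and \eqref{boost} gives the claim for integer $v$. For real $v$ use $\Pi^v\subset\Pi^{\lfloor v\rfloor}$ and increase $C$.
\end{proof}

\begin{lem}\label{lemosc}
For $I\subset[0,1]$ and $1\le\theta\le\log\ell$, there is a variable $\Xi\geq0$ with $\E e^{\theta\Xi}\le e^{|I|\theta^3/12+C\theta}$ and the following property. Let $\gamma$ be a path on a subinterval of $I$ which moves by at least $\Delta$ within some time interval of length at most $h\le1$. Then its $\Pi^v$-weight is at most
\[
\Xi+C\big(1+|v|+\sqrt{\|\gamma\|/h}\big)-\frac{\Delta^2}{18h}.
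\]
\end{lem}

\begin{proof}
Divide $I$ into at most $2\theta^2$ cells of length at most $\theta^{-2}$. Suppose the move occurs between times $t$ and $t'$. Cut $\gamma$ at $t$, at $t'$, and at the ends of the one or two cells containing them. These cells hold at most three pieces each. The rest of $I$ consists of at most three intervals, holding at most one piece each. One of the pieces inside $[t,t']$ moves by at least $\Delta/3$. Apply \eqref{env} to it with the given $h$, and to the other pieces with $h=1$.

The claim follows if $\Xi$ is the maximum, over the choice of cells, of $3\sum_{\text{cells}}\xi+\sum_{\text{intervals}}\xi$. For each choice the summands are independent, and a cell has $\E e^{3\theta\xi}\le e^{C\theta}$. There are at most $4\theta^4$ choices.
\end{proof}

\subsection{Intensity with a quadratic correction}

\begin{assumption}\label{A1}
For some $T\le1$ and $A\geq1$, the Poisson process has intensity $1-\ell^{-2/3}V(x,t)$, where
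\[
|V(x,t)-K(t)x^2|\le A\ell^{-1/3}|x|^3\quad\text{for }0\le t\le T,\ |x|\le\ell^{1/3}/A.
\]
Here $|K|,|K'|\le A$, and for all $\varphi\in H^1_0[0,T]$
\[
Q_K(\varphi):=\int_0^T(\dot\varphi^2+K\varphi^2)\geq A^{-1}\int_0^T\dot\varphi^2.
\]
\end{assumption}

\begin{prop}\label{proploc}
Under Assumption \ref{A1} there are $\delta_0,c_0,C>0$, depending only on $A$, such that the following holds. For an interval $I\subset[0,T]$ and $r\geq1$ let
\[
S_{I,r}=\sup_\gamma\big\{\wt(\gamma)+c_0\|\gamma\|^2\big\}.
\]
The supremum is over paths on subintervals of $I$ with both endpoints in $|x|\le r$ and with $\|\gamma\|\le\delta_0\ell^{1/3}$. Then
\[
\E e^{\theta S_{I,r}}\le e^{|I|\theta^3/12+Cr^2\theta},\qquad1\le\theta\le\log\ell.
\]
\end{prop}

\begin{proof}
We choose a small $\eta$, then a large integer $M\geq1/\eta$, and then a small $\delta_0$. Let $R=\|\gamma\|$. Along $\gamma$ we have $|V-Kx^2|\le\eta x^2$. Also $\mu_v\geq1-\eta$ for $|v|\le(A+1)R^2$. Cut $I$ at the multiples of $1/M$ into intervals $I_j$.

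Suppose first that $\gamma$ oscillates by more than $\eta R$ on some $I_j$. Use Lemma \ref{lemosc} with $v=-(A+1)R^2$ and $h=1/M$. For $M$ large it gives $\wt(\gamma)\le\Xi+C_M-R^2$.

Otherwise let $\varphi$ interpolate $\gamma$ linearly between the multiples of $1/M$ in its domain. On each complete interval use \eqref{env} with $h=1/M$ and
\[
v=\min_{t\in I_j}V(\gamma(t),t)\geq M\int_{I_j}K\varphi^2-C\eta R^2.
\]
On the at most two incomplete intervals use $h=1$ and $v=-(A+1)R^2$. This gives
\[
\wt(\gamma)\le\sum_j\xi_{I_j}+C_M(1+R)+C\eta R^2-\int\big((1-\eta)\dot\varphi^2+K\varphi^2\big).
\]
The boundary values of $\varphi$ are at most $r'=r+\eta R$ in absolute value. Subtract the linear function with these boundary values and extend by zero, obtaining $\varphi_0\in H^1_0[0,T]$. If there is no complete interval, put $\varphi_0=0$. Then
\[
\int\dot\varphi^2\geq\int\dot\varphi_0^2\geq\|\varphi_0\|^2,\qquad\Big|\int K(\varphi^2-\varphi_0^2)\Big|\le Cr'(\|\varphi_0\|+r'),
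\]
and $R\le\|\varphi_0\|+2r'$. By Assumption \ref{A1}, the integral in the bound for $\wt(\gamma)$ is at least $cR^2-Cr'^2$, with $c,C$ independent of $\eta$. For small $\eta$ we obtain $\wt(\gamma)\le\sum_j\xi_{I_j}+Cr^2-c_0R^2$. The $\xi_{I_j}$ are independent, so \eqref{ximgf} completes the proof.
\end{proof}

If $T=1$, let $W$ be the maximal weight of a path from $(0,0)$ to $(0,1)$ with $\|\gamma\|\le\delta_0\ell^{1/3}$. In all statements about $W$, the number $\delta_0$ may be replaced by any smaller positive constant.

\begin{cor}\label{cortail}
Under Assumption \ref{A1} with $T=1$,
\begin{align}
\Pb(|W|>z)&\le Ce^{-cz},&&0\le z\le(\log\ell)^3,\label{Wtight}\\
\Pb(W>z)&\geq e^{-\frac43z^{3/2}-C\sqrt z},&&1\le z\le\tfrac12\log\ell.\label{Wlow}
\end{align}
\end{cor}

\begin{proof}
The upper tail in \eqref{Wtight} is Proposition \ref{proploc} with $\theta=1$. Let $W_R$ be the maximal $\Pi^0$-weight of a path from $(0,0)$ to $(0,1)$ with $\|\gamma\|\le R$. By Lemma \ref{lemosc} with $\Delta=\|\gamma\|$ and $h=1$, all other paths have weight at most $\Xi-R^2/20$ once $R$ is large. With $\theta=1$ and \eqref{lowtail} we get $\Pb(W_R<-R^2/40)\le Ce^{-cR^2}$. With $\theta=2\sqrt z$, \eqref{uplow} and a large constant $R$ we get $\Pb(W_R>z)\geq cz^{-3/2}e^{-\frac43z^{3/2}}$.

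On $|x|\le2R$ our process contains $\Pi^v$ with $v=CR^2$. By the dilation in \eqref{dilate}, $W$ stochastically dominates $\mu_v^{1/3}W_R-CR^2$, where $W_R$ is taken with parameter $\mu_v\ell$. Both remaining bounds follow.
\end{proof}

\subsection{Charts along geodesics}\label{charts}

Let $(\alpha(t),\beta(t))$, $0\le t\le T$, be a geodesic parametrized by length, and extend it slightly at both ends. Its \emph{chart} is the order preserving map $(a,b)\mapsto(\alpha(a/\ell),\beta(b/\ell))$. The preimage of $\Pi$ has intensity $F(t+z,t-z)$ at the scaled point $(x,t)$, where $z=\ell^{-1/3}x$ and
\[
F(a,b)=\varrho(\alpha(a),\beta(b))\,\alpha'(a)\,\beta'(b).
\]
On the diagonal $F=1$, and the geodesic equation says that the normal derivative of $F$ vanishes there. Hence $\partial_a^2\log F=\partial_b^2\log F=-\partial_a\partial_b\log F$ on the diagonal. With $K$ given by the formula in \eqref{K}, it follows that
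\[
F(t+z,t-z)=1-K(t)z^2+O(|z|^3).
\]
In particular, the curve $z=\varepsilon\varphi(t)$ has length $T-\frac{\varepsilon^2}2Q_K(\varphi)+O(\varepsilon^3)$.

So Assumption \ref{A1} holds for a geodesic without conjugate points, with one value of $A$ on compact families. A subsegment of length $T'$ can be rescaled to unit time by replacing $\ell$ with $T'\ell$. This multiplies $K$ by $T'^2$ and preserves Assumption \ref{A1}.

\begin{lem}\label{lemconj}
For $w\in\mathcal M$, we have $g''(w)<0$ if and only if $Q_{K_w}$ is positive definite.
\end{lem}

\begin{proof}
The form is nonnegative because $\Gamma_w$ is a maximizer. If it is not definite, it vanishes on its lowest eigenfunction $\varphi$, which is positive on $(0,1)$. The curve $z=\varepsilon\varphi$ then has length $1-O(\varepsilon^3)$. It crosses level $\frac12$ at distance of order $\varepsilon$ from $p_w$, so $g''(w)=0$. Conversely, $g''(w)=-Q_{K_w}(\varphi)$, where now $\varphi\ne0$ is the derivative of $\Gamma_{w'}$ at $w'=w$ in the chart.
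\end{proof}

The next lemma is a version of the localization in \cite{DZ95} which allows infinitely many maximizers.

\begin{lem}\label{lemmacro}
Fix $\varepsilon>0$. With probability tending to one, every curve from $\mathbf 0$ to $\mathbf 1$ attaining $L(\Pi)$ is within $\varepsilon$ of some $\Gamma_w$, $w\in\mathcal M$.
\end{lem}

\begin{proof}
By \eqref{Wtight}, applied to the halves of a maximizer, $L(\Pi)\geq(2-o(1))\ell$ with probability tending to one. The curves at distance at least $\varepsilon$ from all maximizers form a compact set. Fix one of them, and let $B_j$ be the rectangles spanned by its consecutive points at levels $j2^{-M}$. As $M\to\infty$, the sum $\sum_j(|B_j|\max_{B_j}\varrho)^{1/2}$ converges to its length, by dominated convergence. So the sum is below $1$ for some $M$, and remains so when the rectangles are slightly enlarged.

The enlarged rectangles cover all nearby curves. By \eqref{mgf}, with probability tending to one, none of these curves carries more than $(2-c)\ell$ points. Compactness finishes the proof.
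\end{proof}

\section{Proof for nondegenerate maximizers: Theorem \ref{thmprod}}\label{secprod}

\begin{lem}\label{lemthin}
For fixed $v\in\R$,
\[
\LL^v_\ell(x,t;x',t')-\LL_\ell(x,t;x',t')\to-v(t'-t)
\]
in probability, uniformly on compact subsets of $\{t<t'\}$.
\end{lem}

\begin{proof}
By \eqref{dilate} and iii), the pair $(\LL_\ell,\LL^v_\ell+v(t'-t))$ is tight. Any limit point $(\LL,\LL')$ consists of two directed landscapes. The restrictions of this pair to disjoint time slabs are independent. We must show that $\LL=\LL'$.

Take an optimal path for the denser of the two Poisson processes. It carries $(2+o(1))\ell(t'-t)$ points. Each of them is missing from the sparser process independently, with probability $(|v|+o(1))\ell^{-2/3}$. So in the limit the two maximal weights differ by an amount in $[0,2|v|(t'-t)]$. Hence, for all arguments,
\begin{equation}\label{lip}
|\LL'-\LL|(x,t;x',t')\le|v|(t'-t).
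\end{equation}

Fix points $p,p'$, at times $0$ and $1$ for ease of notation, and let $Z=(\LL'-\LL)(p;p')$. Cut $[0,1]$ into $M$ equal slabs. Let $Y_j$ be the passage value from $p$ to $p'$ obtained by composing $\LL'$ on the first $j$ slabs with $\LL$ on the others. Each $Y_j$ has the law of $\LL(p;p')$ and is integrable. We have $Z=Y_M-Y_0$, and $|Y_j-Y_{j-1}|\le|v|/M$ by \eqref{lip}.

Let $\mathcal F_j$ be generated by both landscapes before and after the $j$th slab. On that slab, $\LL$ and $\LL'$ have the same law and are independent of $\mathcal F_j$. Thus $\E(Y_j-Y_{j-1}\mid\mathcal F_j)=0$. For any bounded $\mathcal F_j$-measurable variables $Z_j$ we obtain
\begin{equation}\label{swap}
\E Z^2=\sum_j\E\big[(Y_j-Y_{j-1})(Z-Z_j)\big]\le\frac{|v|}M\sum_j\E|Z-Z_j|.
\end{equation}
Evaluate
\[
\max_x\big[\LL(p;x,\tfrac{j-1}M)+\LL(x,\tfrac jM;p')\big]
\]
for $\LL'$ and for $\LL$. Let $Z_j$ be the difference, truncated to $[-|v|,|v|]$, and put $Z_1=Z_M=0$. The landscapes are continuous and inherit the parabolic decay in \eqref{env}. So $Z_j\to Z$ almost surely as $M\to\infty$, uniformly for $j/M$ in compact subsets of $(0,1)$. By bounded convergence the right side of \eqref{swap} tends to zero, and $Z=0$.
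\end{proof}

\begin{prop}\label{propconv}
Under Assumption \ref{A1} with $T=1$ and $K$ fixed, $\chi_K$ is almost surely finite and $W$ converges in law to $\chi_K$.
\end{prop}

\begin{proof}
The variables $W$, $S_{[0,1],1}$ and $\xi_{[0,1]}$ are tight. Pass to a subsequence and use Lemma \ref{lemthin} and Skorokhod representation. We may then assume that almost surely these three variables converge, and that $\LL^v_\ell\to\LL-v(t'-t)$ locally uniformly for every rational $v$. Let $W_\infty$ be the limit of $W$. We show that $W_\infty=\chi_K$. In this proof, constants may be random.

\emph{Upper bound.} Let $\gamma_\ell$ attain $W$. Since $c_0\|\gamma_\ell\|^2\le S_{[0,1],1}-W$, these paths are uniformly bounded. Suppose $\gamma_\ell$ moves by $\eta$ within time $h$. Cutting it into three pieces and using \eqref{env} gives $W\le C+Ch^{-1/2}-\eta^2/(2h)$, which is impossible for small $h$. So the paths are equicontinuous, and a subsequence converges uniformly to some $\gamma$.

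Fix a partition $(t_i)$ and rationals $v_i<\min_{[t_{i-1},t_i]}K\gamma^2$. For large $\ell$, the points on the $i$th piece of $\gamma_\ell$ belong to $\Pi^{v_i}$. Therefore
\[
W_\infty\le\sum_i\big[\LL(\gamma(t_{i-1}),t_{i-1};\gamma(t_i),t_i)-v_i(t_i-t_{i-1})\big].
\]
Refining the partition gives $W_\infty\le|\gamma|_{\LL}-\int K\gamma^2\le\chi_K$.

\emph{Lower bound.} Take any $\gamma$ in \eqref{chi} with $|\gamma|_{\LL}>-\infty$, and fix $\eta\in(0,1)$. Put $t_i=i/M$ and $q_i=(\gamma(t_i),t_i)$. We have
\[
|\gamma|_{\LL}\le\LL(q_0;q_{i-1})+\LL(q_{i-1};q_i)+\LL(q_i;q_M),
\]
where terms with equal endpoints are omitted. The outer terms are bounded above by \eqref{env}. Hence $\LL(q_{i-1};q_i)\geq-C$, uniformly in $i$ and $M$.

Let $B_i=\{|x-\gamma(t_{i-1})|\le\eta,\ t_{i-1}\le t\le t_i\}$. Choose a rational $v_i$ with $0<v_i-\max_{B_i}K(t)x^2<\eta$. Cut a path from $q_{i-1}$ to $q_i$ that leaves $B_i$ at its first exit. By \eqref{env}, its $\Pi^{v_i}$-weight is at most $C+C\sqrt M-M\eta^2/2$. So for large $M$, and then large $\ell$, the optimal path for $\Pi^{v_i}$ stays in $B_i$. Its points then belong to our process. Concatenating these paths gives
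\[
W_\infty\geq\sum_i\big[\LL(q_{i-1};q_i)-v_i/M\big]\geq|\gamma|_{\LL}-\frac1M\sum_iv_i.
\]
Let $M\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmprod}]
By Lemma \ref{lemconj}, Assumption \ref{A1} holds with $T=1$ in the chart of each $\Gamma_w$, $w\in\mathcal M$. Let $W^w$ be the corresponding variable $W$. By Lemma \ref{lemmacro}, $L(\Pi)=2\ell+\ell^{1/3}\max_wW^w$ with probability tending to one. By Proposition \ref{propconv}, $W^w$ converges in law to $\chi_{K_w}$. It remains to decouple these variables, which we do as in \cite{Ne18}.

Each $W^w$ is an increasing function of $\Pi$. The FKG inequality gives
\[
\Pb\big(\max_wW^w\le z\big)\geq\prod_w\Pb(W^w\le z).
\]
For the opposite bound, force the path through $\Gamma_w(\varepsilon)$ and $\Gamma_w(1-\varepsilon)$. This gives $W^w\geq U^w+\tilde W^w$, where $U^w$ is the contribution of the two end pieces and $\tilde W^w$ that of the middle piece. By iv), distinct maximizers meet only at the corners. If the middle pieces are confined to sufficiently narrow tubes, the $\tilde W^w$ are therefore independent. By \eqref{Wtight} and rescaling, $\limsup_\ell\Pb(U^w<-\eta)\le Ce^{-c\eta\varepsilon^{-1/3}}$. Hence
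\[
\limsup_\ell\Pb\big(\max_wW^w\le z\big)\le\prod_w\Pb\big((1-2\varepsilon)^{1/3}\chi_{K_w^\varepsilon}\le z+\eta\big)+Ce^{-c\eta\varepsilon^{-1/3}},
\]
where $K^\varepsilon_w(t)=(1-2\varepsilon)^2K_w(\varepsilon+(1-2\varepsilon)t)$.

The function $\lambda\mapsto\chi_{K_w+\lambda}$ is convex. It is finite near $0$ by Proposition \ref{propconv}, so it is continuous at $0$. Since $\chi_K$ is decreasing in $K$ and $K_w^\varepsilon\to K_w$ uniformly, we have $\chi_{K^\varepsilon_w}\to\chi_{K_w}$. Let $\varepsilon\to0$ and then $\eta\to0$.
\end{proof}

\section{Proof for degenerate maximizers: Theorem \ref{thmgumbel}}\label{secgum}

\subsection{Shifting a high droplet}

Let $N\to\infty$ and $H\to\infty$ with $H\le\log N$, and let $1\le\omega=o(\sqrt H)$. Put $\fh(x)=\LL_N(0,0;x,1)$ for $|x|\le\omega$.

\begin{prop}\label{propshift}
Fix $U,\varepsilon>0$. For every sufficiently small $\eta>0$, the following holds for large $N$. Let $\mathcal A$ be a measurable set of functions $f$ on $[-\omega,\omega]$ with $|\sup f-H|\le\eta H$. Let $u\in N^{-1/3}\Z$ with $|u|\le U/\sqrt H$. Then
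\[
\Pb(\fh-u\in\mathcal A)\le(1+\varepsilon)e^{-2u\sqrt H}\,\Pb(\fh\in\mathcal A)+e^{-\frac32H^{3/2}}.
\]
\end{prop}

\begin{proof}
Take $\eta\le1/100$, and call a quantity \emph{small} if it is $O(e^{-\frac85H^{3/2}})$.

\emph{Step 1: the endpoints are close to the maximum.} We claim that the event
\begin{equation}\label{ends}
\sup\fh\geq0,\qquad\min\{\fh(-\omega),\fh(\omega)\}<\sup\fh-\eta H
\end{equation}
has small probability. Fix a small $h>0$. By \eqref{env}, a path contributing to $\fh$ with $|\gamma(1-h)|>4\sqrt H$ has weight at most $2\xi_{[0,1]}-8H$. This is negative outside an event of small probability. Since $\omega\sqrt H=o(H)$, the remaining paths have weight at most
\[
\sup_{|x|\le4\sqrt H}\big[\LL_N(0,0;x,1-h)-x^2/h\big]+\xi_{[1-h,1]}+o(H).
\]
Choose $x_*$ attaining this supremum up to an error $1$, as a function of the points before time $1-h$. Then
\[
\fh(\pm\omega)\geq\LL_N(0,0;x_*,1-h)+\LL_N(x_*,1-h;\pm\omega,1).
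\]
By independence and \eqref{lowtail}, the last term is at least $-x_*^2/h-\eta H/3$, except with probability $C\exp(-c(\eta H)^{3/2}h^{-1/2})$. By \eqref{ximgf}, $\xi_{[1-h,1]}\le\eta H/3$ with an exception of the same size. Taking $h$ small in terms of $\eta$ proves the claim.

\emph{Step 2: between the endpoints the line is a free bridge.} We pass to the integer heights of ii), on the window $[-y,y]$ with $y=\omega N^{2/3}$. Let $\mathcal R$ be the set of integers $2N+zN^{1/3}$ with $|z-H|\le3\eta H$. Put $x_1=\lfloor2N+HN^{1/3}/2\rfloor$.

Given $\hh_0$, the lines $\hh_{j-1}+1$, $j\le0$, form a copy of the whole family conditioned to have its top line at most $\hh_0$. This is a decreasing event for the Poisson process of the copy. By the FKG inequality,
\[
\Pb\Big(\max_{[-y,y]}\hh_{-1}>x_1\,\Big|\,\hh_0\Big)\le\Pb\Big(\max_{[-y,y]}\hh_0>x_1\Big).
\]
By Lemma \ref{lemenv}, the event that $\hh_0(y)\in\mathcal R$ and $\max_{[-y,y]}\hh_{-1}>x_1$ thus has probability at most
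\[
\exp\Big(-\tfrac43H^{3/2}\big[(1-3\eta)^{3/2}+2^{-3/2}-o(1)\big]\Big),
\]
which is small.

Let $\mathrm{Br}_{x,x'}$ be the law of the bridge from $x$ to $x'$ on $[-y,y]$ of the walk that jumps up and down at rate one each. Given its endpoints and the lower lines, $\hh_0$ is such a bridge conditioned to stay above $\hh_{-1}$. Write $\BI$ for the modified Bessel function. For $x,x'\in\mathcal R$, the reflection principle and the local limit theorem for moderate deviations give
\[
\mathrm{Br}_{x,x'}(\text{hit }x_1)=\frac{\BI_{x+x'-2x_1}(4y)}{\BI_{x-x'}(4y)}\le Ce^{-cH^2/\omega}.
\]
This is small too. So, uniformly over sets $\mathcal B$ of trajectories with endpoints in $\mathcal R$, and up to a small error,
\begin{equation}\label{bridge}
\Pb(\hh_0\in\mathcal B)=\sum_{x,x'\in\mathcal R}\Pb(\hh_0(-y)=x,\hh_0(y)=x')\,\mathrm{Br}_{x,x'}(\mathcal B).
\end{equation}

\emph{Step 3: the law of the endpoints.} We have $2N'=2N-(\omega^2+o(1))N^{1/3}$, and $\omega^2=o(H)$. By \eqref{olver} and log-concavity,
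\begin{equation}\label{ratio}
\BJ_{x+1}/\BJ_x=\exp\big(-(1+o(1))\sqrt z\,N^{-1/3}\big)
\end{equation}
for $x=2N+zN^{1/3}$ with $H/2\le z\le2H$. For larger $x$ the ratio only decreases. With $x_0=\min\mathcal R$ it follows that for $x\geq x_0$
\begin{equation}\label{Jbound}
\BJ_x\le N^{-1/3}\exp\Big(-\tfrac23\big((1-3\eta)H\big)^{3/2}-\tfrac12\sqrt H\,N^{-1/3}(x-x_0)\Big).
\end{equation}
Note also that $|\log\zeta|\le3\omega N^{-1/3}=o(\sqrt H\,N^{-1/3})$.

Let $n_\pm$ be the number of lines at or above $x_0$ at $\pm y$. If we replace the probabilities in \eqref{bridge} by $P_2(x,x')$, the total error is at most
\[
\E\big[n_-n_+;\max(n_-,n_+)\geq2\big]\le2\sum_\pm\E\,n_\pm(n_\pm-1)\le4(\E n_+)^2.
\]
The last inequality holds because the kernel is symmetric. By \eqref{Jbound} this error is small.

The generating function of the Bessel functions gives
\[
\sum_{i\in\Z}\zeta^{-i}\BJ_{x+i}\BJ_{x'+i}=\zeta^{(x+x')/2}\,\BI_{x-x'}(4y).
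\]
In \eqref{twopoint}, drop the first product and extend the last sum to all $i\in\Z$. Each term dropped or added has four factors obeying \eqref{Jbound}. So the total error over $\mathcal R^2$ is small. We conclude that \eqref{bridge} holds, up to a small error, with the probabilities replaced by
\[
\nu(x,x')=\BI_{x-x'}(4y)\sum_{i\geq0}\phi(x+i)\phi(x'+i),\qquad\phi(x)=\zeta^{x/2}\BJ_x.
\]
The function $\phi$ also satisfies \eqref{ratio}. The terms with $i>\eta HN^{1/3}$ are thus a vanishing fraction of the sum. For $j=uN^{1/3}$ and $x,x'\in\mathcal R$ we get
\[
\nu(x+j,x'+j)=\exp\big(-2u\sqrt H+O(U\eta)+o(1)\big)\,\nu(x,x').
\]

By Step 1 we may remove from $\mathcal A$ all functions with an endpoint more than $\eta H$ below their supremum. Then both $\mathcal A$ and $\mathcal A+u$ have their endpoints in $\mathcal R$. The bridge laws are translation invariant, so the proposition follows.
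\end{proof}

\subsection{The tail of one competitor}

From now on $k\geq2$. We put
\[
s=s_n,\qquad\kappa=\tfrac13(1-1/k)\in[\tfrac16,\tfrac13],\qquad R=s^{1/100},
\]
so that $e^{\frac43s^{3/2}}=\ell^\kappa$. Fix a compact neighborhood $\mathcal W$ of $\mathcal M$ inside the open set where both halves of $\Gamma_w$ are regular. Let $\psi_w$ describe $\Gamma_w$ as a function of the level. Then
\begin{equation}\label{sep}
|\psi_w(\tau)-\psi_{w'}(\tau)|\geq c\min(\tau,1-\tau)\,|w-w'|,\qquad w,w'\in\mathcal W.
\end{equation}
Indeed, on each half $\partial_w\psi_w$ is a Jacobi field. It has a simple zero at the corner, has no other zero, and equals $1$ at level $\frac12$. This gives \eqref{sep} locally on a neighborhood of $\mathcal W$. It extends to all pairs because, by uniqueness of the halves, the $\Gamma_w$ do not cross.

For a curve $\Gamma$ from $\mathbf 0$ to $\mathbf 1$ put $X(\Gamma)=\ell^{-1/3}(\#(\Pi\cap\Gamma)-2\ell)$. Fix a sufficiently small $\delta_1>0$. Call a curve through $p_w$ \emph{admissible} if it is within $\delta_1$ of $\Gamma_w$. Call it \emph{straight} if it is within $\sqrt R\,\ell^{-1/3}$ of $\Gamma_w$.

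Consider those intervals $I_i=R\ell^{-1/3}[i,i+1]$ that lie in $\mathcal W$. Let $I$ be one of them or the union of two consecutive ones. Let $X_I$ be the maximum of $X(\Gamma)$ over admissible curves through some $p_w$ with $w\in I$. Let $X_I^\circ$ be the same maximum over straight curves. Put
\[
D(w)=2\ell^{2/3}(1-g(w)),\qquad D_I=\min_ID,
\]
and write $X_i,X_i^\circ,D_i$ when $I=I_i$. By Lemma \ref{lemmacro},
\begin{equation}\label{max}
\Pb\big(L(\Pi)=2\ell+\ell^{1/3}\max_iX_i\big)\to1.
\end{equation}

We use the charts of the two halves of a curve $\Gamma_{w_0}$, reversing time for the second half. In the first chart, $d(\mathbf 0,\cdot)=t+O(z^2)$ near $p_{w_0}$, by smoothness and the first variation formula. The second chart is analogous. So if $\Gamma$ is admissible and passes through $p_w$, where $|w-w_0|\le r\ell^{-1/3}$ and $1\le r\le2R$, then
\begin{equation}\label{split}
X(\Gamma)=\wt(\gamma_1)+\wt(\gamma_2)-D(w)+O(r^2).
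\end{equation}
Here $\gamma_1,\gamma_2$ are the halves of $\Gamma$ in the two charts. Their endpoints lie in $|x|\le Cr$. Their domains lie in deterministic intervals of total length at most $1+Cr\ell^{-1/3}$. They use opposite sides of level $\frac12$, so suprema over $\gamma_1$ and over $\gamma_2$ are independent. Proposition \ref{proploc} applies to both.

Given $\sigma$ of order $s$, we call a probability \emph{negligible} if it is $O(\exp(-\frac43\sigma^{3/2}-cR\sqrt s))$ for some $c>0$.

\begin{lem}\label{lemrough}
Let $\sigma=m+D_I\in[s/2,9s]$. Then $\Pb(X_I>m)\le e^{-\frac43\sigma^{3/2}+C\sqrt s}$, and $\Pb(X_I>m\geq X^\circ_I)$ is negligible. If $D_I\le9s$, then also $\Pb(X_I>m)\geq e^{-\frac43\sigma^{3/2}-C\sqrt s}$.
\end{lem}

\begin{proof}
Cover $I$ by at most $3R$ intervals of length $\ell^{-1/3}$. On each, use \eqref{split} with $r=1$ and Proposition \ref{proploc} with $\theta=2\sqrt\sigma$. This gives the upper bound. A curve that is not straight has $\max_j\|\gamma_j\|\geq c\sqrt R$, which gives an extra factor $e^{-cR\theta}$.

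For the lower bound take $w\in I$ with $D(w)=D_I$, and let $T_1,T_2$ be the lengths of the halves of $\Gamma_w$. Then $T_1+T_2=1-O(s\ell^{-2/3})$. By \eqref{Wlow} and rescaling, the $j$th half admits a path of weight above $T_j\sigma+1$ with probability at least $\exp(-\frac43T_j\sigma^{3/2}-C\sqrt s)$. The two events are independent.
\end{proof}

\begin{prop}\label{propreg}
Suppose $m=(1+o(1))s$ and $D_I=o(s)$. Then, uniformly in such $I$ and in bounded $u$,
\[
\Pb\Big(X_I>m+\frac u{2\sqrt s}\Big)=(e^{-u}+o(1))\,\Pb(X_I>m).
\]
\end{prop}

\begin{proof}
Put $\sigma=m+D_I$, $\theta=2\sqrt\sigma$, $\delta=s^{-0.6}$ and $x_0=s^{-0.15}$. Below, $m'$ is any number with $|m'-m|\le1$. By Lemma \ref{lemrough}, negligible probabilities are $o(\Pb(X_I>m'))$. We work in the first chart of $\Gamma_{w_0}$ for some $w_0\in I$.

\emph{Step 1: the first slab can be made homogeneous.} The first half of a straight curve lies in a tube $|x|\le C_1R$. Let $X'$ be the maximum over admissible curves with this property. Thus $X_I^\circ\le X'\le X_I$. Define $X''$ in the same way, but with $\Pi^0$ in place of our process during the time $[0,\delta]$.

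In the tube, both processes lie between $\Pi^v$ and $\Pi^{-v}$, where $v=CR^2$. Take an optimal curve for the version that uses $\Pi^{-v}$ in the slab. By \eqref{mgf} it has at most $3\delta\ell$ points there, except with probability $e^{-c\delta\ell}$. Each of them is missing from $\Pi^v$ independently, with probability at most $2v\ell^{-2/3}$. By a binomial tail bound, outside a negligible event,
\[
|X'-X''|\le\varepsilon_1:=C\delta R^2=o(s^{-1/2}).
\]

Let $B(x)$ be the best contribution to $X''$ of the part of the curve after the point $(x,\delta)$. Put $B^*=\sup B+D_I$. The function $B$ is independent of the slab. By \eqref{split} and Proposition \ref{proploc},
\begin{equation}\label{Bmgf}
\E e^{\theta B^*}\le e^{(1-\delta)\theta^3/12+CR^2\theta},\qquad R^2\theta=O(s^{0.52}).
\end{equation}
Let $f(x)=\LL_\ell(0,0;x,\delta)$ for $|x|\le x_0$, and let $Y=\sup_{|x|\le x_0}(f+B)$.

The events $\{X''>m'\}$ and $\{Y>m'\}$ can differ only if some path from the origin in the slab has $\|\gamma\|>x_0$ and $\Pi^0$-weight above $\sigma-1-B^*$. Use Lemma \ref{lemosc} with $\Delta=\|\gamma\|$ and $h=\delta$. Since $x_0^2/\delta=s^{0.3}$ and $\sqrt{x_0/\delta}=s^{0.225}$, such a path has weight at most $\Xi-s^{0.3}/20$. By \eqref{Bmgf}, the probability in question is at most $\exp(-\frac43\sigma^{3/2}-cs^{0.8})$. Together with Lemma \ref{lemrough}, this shows that up to negligible terms
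\begin{equation}\label{XY}
\Pb(Y>m'+\varepsilon_1)\le\Pb(X_I>m')\le\Pb(Y>m'-\varepsilon_1).
\end{equation}

\emph{Step 2: the slab carries its share of the excess.} Let $f^*=\sup f$, so that $f^*\le\xi_{[0,\delta]}+1$. Fix a small $\eta$ and put $\theta_\pm=(1\pm\eta/8)\theta$. By Markov's inequality,
\begin{align*}
&\Pb\big(f^*+B^*>\sigma-2,\ \pm(f^*-\delta\sigma)>\eta\delta\sigma/2\big)\\
&\qquad\le e^{-\theta(\sigma-2)}\,e^{-(\theta_\pm-\theta)(1\pm\eta/2)\delta\sigma}\;\E e^{\theta B^*}\,\E e^{\theta_\pm f^*}\\
&\qquad\le\exp\big(-\tfrac43\sigma^{3/2}-c\eta^2\delta\sigma^{3/2}+CR^2\theta\big).
\end{align*}
This is negligible, because $\delta\sigma^{3/2}$ has order $s^{0.9}$.

\emph{Step 3: the shift.} We have $f(x)=\delta^{1/3}\fh(\delta^{-2/3}x)$, where $\fh$ is as in Proposition \ref{propshift} with
\[
N=\delta\ell,\qquad H=\delta^{2/3}\sigma\sim s^{0.6},\qquad\omega=s^{0.25}.
\]
Let $j\in\ell^{-1/3}\Z$ with $j=O(s^{-1/2})$. Condition on $B$, and apply that proposition to the rescaled version of
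\[
\mathcal A=\big\{\tilde f:\ \sup(\tilde f+B)>m',\ |\sup\tilde f-\delta\sigma|\le\eta\delta\sigma\big\}.
\]
This set is empty unless $B^*\geq\sigma-1-(1+\eta)\delta\sigma$. By \eqref{Bmgf}, the error term of the proposition therefore contributes at most
\[
\exp\Big(-\tfrac43\sigma^{3/2}+\big(\tfrac43+2\eta-\tfrac32\big)\delta\sigma^{3/2}+CR^2\theta\Big),
\]
which is negligible. With Step 2 we obtain, for every $\varepsilon>0$ and up to a negligible term,
\[
\Pb(Y>m'+j)\le(1+\varepsilon)e^{-2j\sqrt\sigma}\,\Pb(Y>m').
\]
Since $j$ may have either sign, the reverse inequality holds too, with $(1+\varepsilon)^{-1}$ in place of $1+\varepsilon$. The claim now follows from \eqref{XY}, because $\varepsilon_1\sqrt s\to0$ and $\sigma/s\to1$.
\end{proof}

\subsection{Decoupling of the competitors}

We cut off the ends of the curves on two scales. A coarse cut separates all nonadjacent intervals, at a cost $o(s)$. A fine cut separates distant intervals, at a cost below the scale $s^{-1/2}$ of the fluctuations.

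\begin{lem}\label{lemdouble}
If $m=(1+o(1))s$, then uniformly in $|i-j|\geq2$,
\[
\Pb(X^\circ_i>m,\ X^\circ_j>m)\le\ell^{-2\kappa+o(1)}.
\]
\end{lem}

\begin{proof}
Let $\tau_0=C/\sqrt R$ with $C$ large. By \eqref{sep}, between levels $\tau_0$ and $1-\tau_0$, the straight curves for $I_i$ and those for $I_j$ lie in disjoint deterministic sets.

Use \eqref{split} with $r=R$, and cut also at these two levels. Apply Proposition \ref{proploc} to the outer pieces, with $\theta=\sqrt s\,\tau_0^{-1/3}$. Except with probability $\ell^{-2}$, their weights are at most $Cs\tau_0^{1/3}=o(s)$. Then $X_i^\circ>m$ forces the maximal weights of the two inner pieces to add up to at least $(1-o(1))s$. By Proposition \ref{proploc} with $\theta=2\sqrt s$, this has probability at most $\ell^{-\kappa+o(1)}$. The corresponding events for $i$ and $j$ are independent.
\end{proof}

\begin{lem}\label{lemcut}
There are variables $\tilde X_i$, determined by $\Pi$ on deterministic sets $S_i$, with the following properties. The sets $S_i$ and $S_j$ are disjoint if $|i-j|\geq(\log\ell)^{10}$. With probability at least $1-\ell^{-2}$, for all $i$,
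\[
X_i^\circ-1/s\le\tilde X_i\le X_i+1/s.
\]
\end{lem}

\begin{proof}
Let $\tau_1=(\log\ell)^{-10}$. For a straight curve, let $q$ and $q'$ be its points at levels $\tau_1$ and $1-\tau_1$. In $X(\Gamma)$, replace the number of points before $q$ by $2\ell\,d(\mathbf 0,q)$, and the number after $q'$ by $2\ell\,d(q',\mathbf 1)$. Let $\tilde X_i$ be the maximum of the modified quantity over straight curves for $I_i$. Let $S_i$ be the union of these curves between the two levels. Disjointness follows from \eqref{sep}.

Round $q$ down and up to points $q^-,q^+$ of $\ell^{-1}\Z^2$. By \eqref{sep} on a neighborhood of $\mathcal W$, each of these lies on a nearby $\Gamma_{w'}$. Also $\ell\,d(\mathbf 0,q^\pm)=\ell\,d(\mathbf 0,q)+O(1)$. Apply \eqref{Wtight} with $z=(\log\ell)^2$ to the segment from $\mathbf 0$ to $q^\pm$, rescaled to unit time. Then take a union bound over the $O(\ell^2)$ lattice points. With the required probability, two statements hold for all $q$. No straight curve has more than $2\ell\,d(\mathbf 0,q)+E$ points before $q$. Some curve from $\mathbf 0$ to $q$ has at least $2\ell\,d(\mathbf 0,q)-E$ points. Here
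\[
E=C(\tau_1\ell)^{1/3}(\log\ell)^2=o(\ell^{1/3}/s).
\]
The same holds at the other corner. Changing a straight curve below level $\tau_1$ and above level $1-\tau_1$ leaves it admissible. This proves both inequalities.
\end{proof}

\subsection{Proof of Theorem \ref{thmgumbel} and Corollary \ref{corintro}}

\begin{proof}[Proof of Theorem \ref{thmgumbel}]
We first count the competitors. Suppose $k<\infty$. Near a zero $w_0$ of $1-g$ of order $2k$, the function $D$ is comparable to $\ell^{2/3}|w-w_0|^{2k}$. There are finitely many zeros, all of order at most $2k$. Hence both
\[
\#\{i:D_i\le1\}\qquad\text{and}\qquad\#\{i:D_i\le9s\}
\]
are $\ell^\kappa s^{O(1)}$. If $k=\infty$, both are $\ell^{\kappa+o(1)}$. Indeed, near one zero $1-g$ is smaller than every power of the distance, and there are at most $\ell^{1/3}$ intervals in all.

Let $\Sigma(m)=\sum_i\Pb(X_i>m)$ and $m_0=\inf\{m:\Sigma(m)\le1\}$. For $m\geq0$, the intervals with $D_i>9s$ contribute at most $\ell^{1/3-27\kappa+o(1)}=o(1)$ to $\Sigma(m)$. Lemma \ref{lemrough} and the counts give $m_0=(1+o(1))s$. If $k<\infty$, they give $m_0=s+O(1)$.

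They also show that, for each fixed $\varepsilon>0$, the intervals with $D_i>\varepsilon s$ contribute $o(1)$ to $\Sigma(m_0-1)$. This remains true when $\varepsilon=\varepsilon_n\to0$ slowly enough. We discard these intervals, setting $X_i=X_i^\circ=\tilde X_i=-\infty$ for them and for all unused indices. Proposition \ref{propreg} applies to the intervals that remain. Before discarding we had $\Sigma(m_0)\le1<\Sigma(m_0-1/s)$, so $\Sigma(m_0)\to1$.

Put
\[
\Lambda_n=\sum_i\Pb(X_i>m_0\geq X_{i+1})\le1.
\]
If $X_i>m_0$, then either a run of exceedances ends at $i$ or $i+1$, or else $X_{i+2}>m_0$. By Lemmas \ref{lemrough} and \ref{lemdouble}, the last case contributes $o(1)$ to $\Sigma(m_0)$. Thus $\Lambda_n\geq\frac12-o(1)$.

Fix $u$, and set
\[
m=m_0+\frac u{2\sqrt s},\qquad A_i=\{\tilde X_i>m\},\qquad E_i=A_i\setminus A_{i+1}.
\]
No $A_i$ occurs if and only if no $E_i$ occurs. We have $\Pb(E_i)=\Pb(A_i\cup A_{i+1})-\Pb(A_{i+1})$. Apply Lemmas \ref{lemrough} and \ref{lemcut} and Proposition \ref{propreg}, both to single intervals and to pairs. This gives
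\[
\sum_i\Pb(E_i)=e^{-u}\Lambda_n+o(1).
\]

Now use \eqref{stein} with $M=(\log\ell)^{10}+2$. The first error sum is at most $M\ell^{-\kappa+o(1)}$. In the second, adjacent events are disjoint. For $|i-j|\geq2$, outside the exceptional event of Lemma \ref{lemcut}, $E_i\cap E_j$ implies $X_i,X_j>m-1/s$. Either both exceedances come from straight curves, or one of the negligible events of Lemma \ref{lemrough} occurs. By Lemma \ref{lemdouble}, the second error sum is therefore at most
\[
CM\big(\ell^{-\kappa+o(1)}+e^{-cR\sqrt s}\big),
\]
which tends to zero because $M=O(s^{15})$. We conclude that
\[
\Pb\Big(\max_i\tilde X_i\le m_0+\frac u{2\sqrt s}\Big)=\exp(-\Lambda_ne^{-u})+o(1).
\]
By Lemmas \ref{lemrough} and \ref{lemcut}, the same holds for $\max_iX_i$. The theorem follows from \eqref{max}, with $m_n=m_0+(\log\Lambda_n)/(2\sqrt s)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corintro}]
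Let $\varrho_A=1+A(a-b)^2$ and $\varrho_*=\sec^2(\frac\pi2(a-b))$. In the open square, the function
\[
\Phi(a,b)=\frac2\pi\arctan\sqrt{\tan(\pi a/2)\tan(\pi b/2)}
\]
satisfies $4\,\partial_a\Phi\,\partial_b\Phi=\varrho_*$. Along a curve, the inequality of arithmetic and geometric means gives $\frac d{dt}\Phi\geq(\varrho_*\dot a\dot b)^{1/2}$. So a curve from $\mathbf 0$ to $\mathbf 1$ through the open square has $\varrho_*$-length at most $1$. Equality holds for the curves $\tan(\pi a/2)=\lambda\tan(\pi b/2)$, $\lambda>0$.

For $A\le\pi^2/4$ we have $\varrho_A\le\varrho_*$, with equality only on the diagonal. So the diagonal is the unique maximizer, and
\[
J=(1+A/6)^{-1/2},\qquad\varrho=\varrho_A,\qquad K_0=-4A.
\]
If $A<\pi^2/4$, then $Q_{-4A}$ is positive definite. Part i) follows from Lemma \ref{lemconj} and Theorem \ref{thmprod}.

If $A=\pi^2/4$, then $\varrho_*-\varrho_A$ has order $(a-b)^4$ near the diagonal. Testing with the curves above gives $1-g(w)\le Cw^4$. By \eqref{sep}, the $\varrho_A$-length of $\Gamma_w$ is below its $\varrho_*$-length by at least $cw^4$, so $1-g(w)\geq cw^4$. Thus $k=2$, and part ii) follows from Theorem \ref{thmgumbel}.
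\end{proof}

\end{document}
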